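\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\Le}{\mathbb L}
\newcommand{\C}{\mathbb C}
\newcommand{\Pol}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\h}{\mathcal H}
\newcommand{\id}{\iota}
\newcommand{\act}{\triangleright}
\newcommand{\vtp}{\,\overline{\otimes}\,}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[Stationary actions of complex quantum groups]
{Poisson boundaries and stationary actions \\ of complex semisimple quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a complex semisimple quantum group, that is, the Drinfeld double of a $q$-deformed compact semisimple Lie group. We show that the Poisson boundary of every non-degenerate normal state on $\G$ is the quantum flag manifold, and we prove the Nevo--Zimmer structure theorem for actions of $\G$ on arbitrary von Neumann algebras. In particular, if $\G$ is simple of rank at least two, then an ergodic stationary action either preserves its state or contains an equivariant copy of a non-trivial quantum flag manifold. We also obtain the intermediate factor theorem for $\G$. These are quantum group counterparts of theorems of Furstenberg, Zimmer, Nevo--Zimmer and Boutonnet--Houdayer.
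\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The use of Poisson boundaries in rigidity theory rests on two facts about a semisimple Lie group $G$. The first is Furstenberg's Poisson formula \cite{Fu}: the boundary of a non-degenerate absolutely continuous random walk is the flag manifold $G/P$. The second is that, in higher rank, this boundary governs the other actions of $G$. Examples are the factor theorem of Margulis \cite{Ma} and the intermediate factor theorem \cite{Zi,NZ3}. The strongest statement of this kind is due to Nevo and Zimmer \cite{NZ2}: for $G$ simple of rank at least two, an ergodic stationary action either preserves the measure or has a non-trivial flag manifold as a factor. Boutonnet and Houdayer \cite{BH} extended it to actions of $G$ on von Neumann algebras, and deduced rigidity theorems for characters and unitary representations of lattices.

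For quantum groups, boundary theory began with Izumi's work \cite{I} in the discrete case. The boundary of the dual of a $q$-deformed compact group $K_q$ is the quantum flag manifold \cite{I,INT,Tom}. Kalantar, Neufang and Ruan \cite{KNR1,KNR} developed the theory for a locally compact quantum group $\G$. They showed that $\G$ acts on the Poisson boundary $\h_\mu$ of any quantum probability measure $\mu$, and that the boundary $\h_{\Theta(\mu)}$ of the extended Markov operator on $\mathcal B(L_2(\G))$ is the crossed product $\G\ltimes\h_\mu$. They proposed this as a starting point for Zimmer's theory in the quantum setting. Later work has addressed minimal injective extensions \cite{KKM}, Furstenberg--Hamana boundaries of Drinfeld doubles \cite{HHN}, and the entropy of stationary actions \cite{AJ}.

Here we establish both of the above facts for the complex semisimple quantum groups, the Drinfeld doubles $\G$ of the quantum groups $K_q$ \cite{PW,VY}. These are neither compact nor discrete, and in higher rank they have property (T) \cite{Ar}. Theorem \ref{poisson} identifies $\h_\mu$, and hence $\h_{\Theta(\mu)}$, for every non-degenerate normal state $\mu$, with no invariance or moment condition. Our main result, Theorem \ref{main}, describes all ergodic stationary actions of $\G$. Each has a largest quantum flag manifold as a factor, and is a state-preserving extension of it unless the corresponding Levi subgroup has a simple factor of rank one. The Nevo--Zimmer dichotomy (Corollary \ref{dichotomy}) is a special case. The same method gives the intermediate factor theorem (Theorem \ref{ift}). The algebras on which $\G$ acts are arbitrary: they need not be tracial or braided commutative.

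From \cite{NZ2,BH} we take the plan of embedding an action into an induced one and contracting along a singular direction. Two difficulties arise. The first is that the split torus is not available as a subgroup of $\G$. We replace it by the Markov operators attached to highest weight vectors, and analyze them in Soibelman's representations. The second is that the classical proofs end with the Gauss map, which assigns to a point the Lie algebra of its stabilizer; in \cite{BH} this requires a reduction to a commutative invariant subalgebra. No such reduction is possible here, since the flag manifolds themselves are noncommutative. Instead we play two adjacent simple roots against each other, and then isolate the flag manifold by means of Casimir operators.

We now fix notation and state the known results that we use. Let $K$ be a simply connected compact semisimple Lie group with maximal torus $T$, simple roots $\alpha_i$ and fundamental weights $\varpi_i$ $(i\in I)$, Weyl group $W$ with generators $s_i$ and longest element $w_0$, and half sum of positive roots $\rho$. We regard $I$ as the vertex set of the Dynkin diagram. Fix $0<q<1$, let short roots have squared length $2$, and put $q_i=q^{(\alpha_i,\alpha_i)/2}\le q$. We write $\K=K_q$, with the conventions of \cite{NT}. Its Hopf $*$-algebra of matrix coefficients is $(\Pol,\Delta,\varepsilon,S)$, and its Haar state is $h$. The counit $\varepsilon$ and the characters $\ev_t$ $(t\in T)$ are bounded for the norm of $L_\infty(\K)$. We use Sweedler's notation, and $\id$ denotes identity maps.

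Irreducible unitary representations $u=(u_{kl})$ are written in an orthonormal basis of vectors of weights $\lambda_1,\lambda_2,\dots$, where $\lambda_1$ is the highest weight. With $r_k=q^{-(2\rho,\lambda_k)}$ and $d_u=\sum_k r_k=\sum_k r_k^{-1}$ we have
\begin{equation}\label{orth}
h(u_{kl}u_{mn}^*)=\delta_{km}\delta_{ln}\,r_l/d_u,\qquad h(u_{kl}f)=r_kr_l\,h(fu_{kl}).
\end{equation}
Put $\varphi_u=d_u^{-1}\sum_k r_ku_{kk}$ and $\varphi'_u=d_u^{-1}\sum_k r_k^{-1}u_{kk}$. Since $u\otimes v\cong v\otimes u$, the elements $\varphi_u\in\Pol$ commute with one another. The representation of highest weight $\varpi_i$ is denoted by $u^i$. We order its basis so that $\lambda_2=\varpi_i-\alpha_i$, and we set $c_i=u^i_{11}$.

Let $\G$ be the Drinfeld double of $\K$, so that $L_\infty(\G)=L_\infty(\K)\vtp\ell_\infty(\hat\K)$. A \emph{$\G$-algebra} is a von Neumann algebra $M$ with a left action $\gamma$ of $\G$. Equivalently \cite[Section 3]{NV}, $\gamma=(\id\otimes\hat\delta)\delta$, where $\delta$ and $\hat\delta$ are left actions of $\K$ and $\hat\K$ satisfying the Yetter--Drinfeld condition. We encode $\hat\delta$ by the normal maps $x\act y=(x\otimes\id)\hat\delta(y)$, where $x\in\Pol\subseteq\ell_1(\hat\K)$. They make $M$ an $\Pol$-module, and $y\mapsto(u_{kl}\act y)_{k,l}$ is a unital $*$-homomorphism for every $u$. The \emph{regular} elements, those with $\delta(y)\in\Pol\otimes_{\rm alg}M$, form a weak$^*$ dense $*$-subalgebra $\M$. For $y\in\M$ we write $\delta(y)=y_{(-1)}\otimes y_{(0)}$ and $t\cdot y=(\ev_t\otimes\id)\delta(y)$. The Yetter--Drinfeld condition reads
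\begin{equation}\label{YD}
\delta(x\act y)=x_{(1)}y_{(-1)}S(x_{(3)})\otimes x_{(2)}\act y_{(0)}.
\end{equation}
We call $M$ \emph{ergodic} if only scalars are fixed by $\gamma$. We put $E_\K=(h\otimes\id)\delta$, the faithful normal expectation onto the $\K$-fixed elements $M^\K$.

The algebra $L_\infty(\K)$ is a $\G$-algebra, with $\delta=\Delta$ and $x\act f=x_{(1)}fS(x_{(2)})$. For $J\subseteq I$, let $\Le_J$ be the Levi quantum subgroup generated by $T$ and the root subgroups $SU_{q_i}(2)$, $i\in J$. The \emph{quantum flag manifolds} are the invariant subalgebras
\[
B_J=L_\infty(\K/\Le_J),\qquad B=B_\emptyset=L_\infty(\K/T),\qquad B_I=\C1 .
\]
We need two facts about them.
\begin{itemize}
\item[(F1)] Define $\Lambda:B\to\ell_\infty(\hat\K)$ by $\langle\Lambda(f),x\rangle=h(x\act f)$. Then $\Lambda$ is a normal complete order isomorphism onto the space of all $z$ such that $\langle z,\varphi'_ux\rangle=\langle z,x\rangle$ for all $u$ and all $x\in\Pol$ \cite{I,INT,Tom}.
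\item[(F2)] Every invariant unital von Neumann subalgebra of $B$ is one of the $B_J$. Indeed, it comes from a closed quantum subgroup containing $T$ \cite[Theorem 3.1]{NY}, and these are the $\Le_J$ \cite{Tom}.
\end{itemize}

Finally we recall Soibelman's theory. Let $\sigma_i$ be the $*$-representation of $\Pol$ on $\ell_2(\mathbb Z_+)$ obtained by restricting to $SU_{q_i}(2)$ and sending its fundamental matrix to
\[
\begin{pmatrix}a_i&-q_ib_i\\ b_i&a_i^*\end{pmatrix},\qquad a_ie_n=(1-q_i^{2n})^{1/2}e_{n-1},\quad b_ie_n=q_i^ne_n .
\]
Its range lies in the Toeplitz algebra. Tensor products of representations of $\Pol$ are formed by means of $\Delta$. For a reduced word $w=s_{i_1}\cdots s_{i_n}$ put $\sigma_w=\sigma_{i_1}\otimes\dots\otimes\sigma_{i_n}$. Up to equivalence this depends only on $w$. We say that a $*$-representation has \emph{type $w$} if it is equivalent to $\sigma_w\otimes\tau$, where $\tau$ factors through $C(T)$. The following facts can be found in \cite{KS,NT2,RY}.
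\begin{itemize}
\item[(F3)] Every unital $*$-representation of $\Pol$ is the direct sum of parts of types $w\in W$, and representations of different types are disjoint. If $\pi$ has type $w$, then the type of $\pi\otimes\sigma_i$ is the longer of $w$ and $ws_i$, and the type of $\sigma_i\otimes\pi$ is the longer of $w$ and $s_iw$.
\item[(F4)] If $\lambda_k=w\lambda_1$, then the operator $\sigma_w(u_{k1})$ is injective.
\item[(F5)] The representation $\int_T^\oplus\sigma_{w_0}\otimes\ev_t\,dt$ extends to a faithful normal representation of $L_\infty(\K)$.
\end{itemize}

\section{Identification of the Poisson boundary}

From now on $\mu\in L_1(\G)$ is a state which is \emph{non-degenerate}, meaning that $\bar\mu=\sum_{n\ge1}2^{-n}\mu^{\star n}$ is faithful. On a $\G$-algebra $M$ we put $P_\omega=(\omega\otimes\id)\gamma$ for $\omega\in L_1(\G)$. A state $\nu$ on $M$ is \emph{stationary} if $\nu P_\mu=\nu$. By a \emph{stationary action} $(M,\nu)$ we mean a $\G$-algebra with a faithful normal stationary state.

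The algebra $B$ has a normal stationary state. To see this, note that the functionals $\omega=h(f\,\cdot)\otimes x$, with $f,x\in\Pol$, span a dense subspace of $L_1(\G)$, and that for these $P_\omega$ has finite rank on $B$. So $P_\mu$ is a norm limit of normal finite rank maps on $B$, and every $P_\mu$-invariant state is normal. Such a state exists by the Markov--Kakutani theorem. We fix one and call it $\nu_B$.

The next proof relies, as Furstenberg's theory does, on the commutativity of the spherical convolution algebra.

\begin{proposition}\label{bmap}
Let $(M,\nu)$ be an ergodic stationary action. Then every normal $P_\mu$-invariant functional on $M$ is a multiple of $\nu$. Moreover, there is a faithful normal equivariant unital completely positive map $E:M\to B$ with $\nu=\nu_BE$.
\end{proposition}

\begin{proof}
If $P_\mu z=z$, then $(\bar\mu\otimes\nu)(|\gamma(z)-1\otimes z|^2)=0$, so $z$ is a scalar. Put $\mu_n=\frac1n\sum_{k=1}^n\mu^{\star k}$. Every weak$^*$ cluster point of $P_{\mu_n}y$ is fixed by $P_\mu$, and therefore
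\begin{equation}\label{erg}
P_{\mu_n}y\longrightarrow\nu(y)1\quad\text{weak}^*\qquad(y\in M).
\end{equation}
This gives the first assertion.

By \eqref{YD}, for $y\in\M$ we have
\[
E_\K(u_{km}\act y)=\sum_{l,n}h(u_{kl}y_{(-1)}u_{mn}^*)\,u_{ln}\act y_{(0)}.
\]
Together with \eqref{orth} and normality, this yields
\begin{align}
E_\K(u_{km}\act y)&=\delta_{km}\,\varphi_u\act y &&(y\in M^\K),\label{sph1}\\
E_\K(\varphi'_u\act y)&=\varphi_u\act E_\K(y)&&(y\in M).\label{sph2}
\end{align}
By \eqref{sph1}, the restriction of $E_\K P_\omega$ to $M^\K$ is a norm limit of linear combinations of the commuting operators $\varphi_v\act$. Hence
\[
E_\K P_{\mu_n}(\varphi_u\act y)=\varphi_u\act E_\K P_{\mu_n}y\qquad(y\in M^\K).
\]
Passing to the limit by \eqref{erg}, we get $\nu(\varphi_u\act y)=\nu(y)$ for $y\in M^\K$. By \eqref{sph2}, the faithful normal $\K$-invariant state $\nu_0=\nu E_\K$ satisfies $\nu_0(\varphi'_u\act y)=\nu_0(y)$ for all $y\in M$.

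Thus $(\id\otimes\nu_0)\hat\delta$ takes values in the range of $\Lambda$. By (F1) there is a normal unital completely positive map $E:M\to B$ determined by
\[
h(x\act E(y))=\nu_0(x\act y)\qquad(x\in\Pol,\ y\in M).
\]
It is faithful because $hE=\nu_0$, and it is an $\Pol$-module map because $\Lambda$ is injective. From \eqref{YD} and the $\K$-invariance of $\nu_0$ we obtain
\[
y_{(-1)}\,\nu_0(x\act y_{(0)})=S(x_{(1)})x_{(3)}\,\nu_0(x_{(2)}\act y).
\]
The same formula holds for $(B,h)$. Comparing the two gives $\Delta E=(\id\otimes E)\delta$, so $E$ is equivariant. Finally, $\nu_BE$ is a normal stationary state, and hence equals $\nu$.
\end{proof}

We will use the following consequence of (F1):
\begin{equation}\label{rigid}
\text{every normal unital equivariant map $\Phi:B_J\to B$ is the inclusion.}
\end{equation}
Indeed, $h\Phi$ is $\K$-invariant, so $h\Phi=h$ and therefore $\Lambda\Phi=\Lambda$ on $B_J$.

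Let $\Gamma$ be the comultiplication of $\G$. The Poisson boundary $\h_\mu$ is the space $\{y\in L_\infty(\G):(\id\otimes\mu)\Gamma(y)=y\}$ with the Choi--Effros product. By \cite[Proposition 2.1]{KNR}, $\Gamma$ makes it a $\G$-algebra.

\begin{theorem}\label{poisson}
For every non-degenerate state $\mu\in L_1(\G)$, the Poisson transform $\mathcal P=(\id\otimes\nu_B)\gamma$ is an equivariant $*$-isomorphism of $L_\infty(\K/T)$ onto $\h_\mu$. Consequently,
\[
\h_{\Theta(\mu)}\cong\G\ltimes L_\infty(\K/T).
\]
\end{theorem}

\begin{proof}
The map $\mathcal P$ is normal, unital, completely positive and equivariant. It takes values in $\h_\mu$ because $\nu_B$ is stationary.

Let $\nu$ be the restriction of $\mu$ to $\h_\mu$. Then $\nu(P_\omega y)=\omega(y)$ for $y\in\h_\mu$ and $\omega\in L_1(\G)$. So $\nu$ is stationary. It agrees with $\bar\mu$ on $\h_\mu$, so it is faithful. The action on $\h_\mu$ is ergodic, since $\Gamma(y)=1\otimes y$ forces $y\in\C1$. Let $E:\h_\mu\to B$ be given by Proposition \ref{bmap}. Then $E\mathcal P=\id$ by \eqref{rigid}. Also
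\[
\omega(\mathcal PEy)=\nu_B(P_\omega Ey)=\nu(P_\omega y)=\omega(y)\qquad(\omega\in L_1(\G)),
\]
so $\mathcal PE=\id$. A unital complete order isomorphism of von Neumann algebras is a $*$-isomorphism. The last assertion follows from \cite[Theorem 2.4]{KNR}.
\end{proof}

\section{The structure of stationary actions}

By a \emph{boundary pair} $(M,E)$ we mean an ergodic $\G$-algebra $M$ with a faithful normal equivariant unital completely positive map $E:M\to B$. An invariant unital von Neumann subalgebra of $M$, with the restriction of $E$, is again a boundary pair. We record the simple roots in whose direction $E$ is non-constant:
\[
\Sigma(M)=\{i\in I:\ \sigma_i(E(y))\notin\C1\text{ for some }y\in\M\}.
\]
If $\sigma_i(f)$ is a scalar, this scalar is $\varepsilon(f)$, because $\varepsilon$ factors through $\sigma_i$. So for $i\notin\Sigma(M)$ and $y\in\M$ we have
\begin{equation}\label{rightinv}
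(\id\otimes\sigma_i)\Delta E(y)=(\id\otimes\sigma_iE)\delta(y)=E(y)\otimes1.
\end{equation}
Since $E(y)$ is also right $T$-invariant, it follows that
\begin{equation}\label{SigmaJ}
E(M)\subseteq B_J\iff\Sigma(M)\cap J=\emptyset.
\end{equation}

We first realize $M$ inside an induced algebra. The state $\psi=\varepsilon E$ on $\M$ satisfies
\[
(\id\otimes\psi)\delta(y)=E(y),\qquad\psi(x\act y)=\varepsilon(x)\psi(y),\qquad\psi(t\cdot y)=\psi(y).
\]
Let $(H,\vartheta,\Omega)$ be its GNS representation. The formulas
\[
V_t\,\vartheta(y)\Omega=\vartheta(t\cdot y)\Omega,\qquad\pi(x)\vartheta(y)\Omega=\vartheta(x\act y)\Omega
\]
define a unitary representation $V$ of $T$ and a $*$-representation $\pi$ of $\Pol$. Indeed, the matrix $\pi(u)=(\pi(u_{kl}))$ is well defined and isometric because $y\mapsto(u_{kl}\act y)$ is a $*$-homomorphism, and it has the inverse $(\pi(Su_{kl}))$. We call $\pi$ the \emph{fibre representation} of $M$. It satisfies $\vartheta(x\act y)=\pi(x_{(1)})\vartheta(y)\pi(Sx_{(2)})$.

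Put $\Psi=(\id\otimes\vartheta)\delta$ on $\M$. We have $(\id\otimes\omega_\Omega)\Psi=E$, and $\delta(\M)(\Pol\otimes1)$ spans $\Pol\otimes\M$. So $\Psi$ is the restriction to $\M$ of the minimal Stinespring dilation of $E$. It therefore extends to an injective normal $*$-homomorphism $\Psi:M\to L_\infty(\K)\vtp\mathcal B(H)$. With $\tilde\pi=(\id\otimes\pi)\Delta$ we have
\begin{equation}\label{Psi}
(\id\otimes\Psi)\delta=(\Delta\otimes\id)\Psi,\qquad\Psi(x\act y)=\tilde\pi(x_{(1)})\Psi(y)\tilde\pi(Sx_{(2)}).
\end{equation}

Let $p\in\pi(\Pol)'$ be a projection with $p\Omega=\Omega$. By \eqref{Psi},
\[
M(p)=\{y\in M:\ \Psi(y)\text{ commutes with }1\otimes p\}
\]
is an invariant von Neumann subalgebra. For regular $y\in M(p)$ the operator $\vartheta(y)=(\varepsilon\otimes\id)\Psi(y)$ commutes with $p$. So the fibre representation of $M(p)$ is a subrepresentation of $\pi|_{pH}$. When $p$ is the projection onto $\C\Omega$, the algebra $M(p)$ is the multiplicative domain of $E$, which we denote by $D(M)$.

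The first proposition simplifies the fibre representation while retaining a given element of $\Sigma(M)$.

\begin{proposition}\label{contract}
Let $|I|\ge2$, let $(M,E)$ be a boundary pair, and let $i\in\Sigma(M)$. There is an invariant von Neumann subalgebra $M_i\subseteq M$ with $i\in\Sigma(M_i)$ whose fibre representation maps $c_j$ to $1$ for all $j\ne i$ and has only parts of types $1$ and $s_i$.
\end{proposition}

\begin{proof}
Let $p$ be the projection onto the vectors fixed by all $\pi(c_j)$, $j\ne i$. For such a vector $\xi$, unitarity of $\pi(u^j)$ gives
\begin{equation}\label{fixed}
\pi(u^j_{k1})\xi=\pi(u^j_{1k})^*\xi=0\qquad(k\ne1,\ j\ne i).
\end{equation}
By (F4), the component of $\xi$ of type $w$ vanishes unless $w$ fixes all $\varpi_j$ with $j\ne i$, that is, unless $w\in\{1,s_i\}$. On the parts of these two types, $\pi(c_j)$ has the form $1\otimes\tau(c_j)$ and commutes with $\pi(\Pol)$. Hence $p\in\pi(\Pol)'$. Clearly $p\Omega=\Omega$. By \eqref{YD}, $V_t$ commutes with $\pi(c_j)$, and so with $p$. We put $M_i=M(p)$. It remains to prove that $i\in\Sigma(M_i)$.

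Choose a reduced word $w_0=s_{i_1}\cdots s_{i_N}$ with $i_N=i$. Let $\sigma=\sigma_{i_1}\otimes\dots\otimes\sigma_{i_N}$, acting on $\mathcal K=\ell_2(\mathbb Z_+)^{\otimes N}$, and put $\Psi_\sigma(y)=\sigma(y_{(-1)})\otimes\vartheta(y_{(0)})$. In the representation (F5),
\[
\Psi(y)=\int_T^\oplus(1\otimes V_t)\Psi_\sigma(y)(1\otimes V_t)^*\,dt .
\]
So $\Psi_\sigma$ extends normally to $M$, and $y\in M_i$ if and only if $\Psi_\sigma(y)$ commutes with $1\otimes p$.

For a $*$-representation $\kappa$ of $\Pol$ write $R^\kappa_x(Y)=\kappa(x_{(1)})Y\kappa(Sx_{(2)})$. Then
\[
\Psi_\sigma(x\act y)=R_x^{\sigma\otimes\pi}(\Psi_\sigma(y)),\qquad R_x^{\sigma\otimes\pi}(Y\otimes1)=R_x^\sigma(Y)\otimes1 .
\]
We apply this to the elements
\[
x_0=\frac1{|I|-1}\sum_{j\ne i}c_j,\qquad x_m=\frac1m\sum_{k=1}^mx_0^k\quad(m\ge1),
\]
for which the maps $R^\kappa_{x_m}$ are unital and completely positive. Call a tensor position $k$ of $\mathcal K$ \emph{active} if $i_k\ne i$. Let $Q_n$ be the projection onto the span of the vectors $e_{n_1}\otimes\dots\otimes e_{n_N}$ with $n_k\ge n$ for all active $k$. We also write $Q_n$ for $Q_n\otimes1$.

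\smallskip
\emph{Step 1. For $y\in\M$ there are numbers $\epsilon_n\to0$ such that, for all $m$,}
\begin{equation}\label{key}
\big\|Q_n\big(\Psi_\sigma(x_m\act y)-\sigma(y_{(-1)})\otimes\vartheta(x_m\act y_{(0)})\big)Q_n\big\|\le\epsilon_n .
\end{equation}

Let $\eta_1,\eta_2$ be the first two basis vectors of $u^j$. If $i_k\ne j$, the unitary $\sigma_{i_k}(u^j)^*$ fixes $\eta_1\otimes e_l$. If $i_k=j$, it maps this vector to
\[
(1-q_j^{2l+2})^{1/2}\,\eta_1\otimes e_{l+1}-q_j^{l+1}\,\eta_2\otimes e_l .
\]
So on the span of the $\eta_1\otimes e_l$ with $l\ge n$, it differs from the shift by at most $2q^n$ in norm.

Now let $u$ be a tensor product of representations $u^j$ with $j\ne i$, and let $\eta$ be the tensor product of their highest weight vectors. The operator $\sigma(u)^*$ is a product of the unitaries just considered. We replace them, one at a time, by the identity or by the shift. Each shift raises the coordinate on which it acts, so the errors at any one position form a geometric series. We obtain a product $Z$ of shifts in active positions such that
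\begin{equation}\label{shift}
\|\sigma(u)^*(\eta\otimes\zeta)-\eta\otimes Z\zeta\|\le\frac{2Nq^n}{1-q}\,\|\zeta\|\qquad(\zeta\in Q_n\mathcal K).
\end{equation}
Let $c=(\omega_\eta\otimes\id)(u)$ be the corresponding product of the $c_j$. Then
\[
\Psi_\sigma(c\act y)=(\omega_\eta\otimes\id)\big(\sigma(u)_{12}\,\pi(u)_{13}\,\Psi_\sigma(y)_{23}\,\pi(u)_{13}^*\,\sigma(u)_{12}^*\big).
\]
By \eqref{shift}, its compression by $Q_n$ is within $4Nq^n\|y\|/(1-q)$ of the compression of
\[
Z^*\sigma(y_{(-1)})Z\otimes\vartheta(c\act y_{(0)}).
\]
For $f\in\Pol$, the operator $\sigma(f)$ is a finite sum of elementary tensors whose factors are Toeplitz plus compact. Hence $\|Q_n(Z^*\sigma(f)Z-\sigma(f))Q_n\|\to0$ uniformly in $Z$. This proves \eqref{key} with $c$ in place of $x_m$, uniformly in $c$. Each $x_m$ is a convex combination of such elements $c$, so \eqref{key} follows.

\smallskip
\emph{Step 2. For every $n$, $R^\sigma_{x_m}(Q_n)\to1$ weak$^*$ as $m\to\infty$.}

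If $\omega_0$ is a state on $\mathcal B(\mathcal K)$, every cluster point $\omega$ of the states $\omega_0R^\sigma_{x_m}$ is $R^\sigma_{x_0}$-invariant. It suffices to show that such an $\omega$ vanishes on the projections onto $\{n_k=l\}$, for all active $k$ and all $l$. We use induction on $k$.

Let $z_l$ be the projection onto $\{n_k\le l\}$, with $z_{-1}=0$. The positions after $k$ do not contribute to $R^\sigma_{c_j}(z_l)$. By the induction hypothesis, $\omega$ is unchanged by compression to the subspace on which all active coordinates before $k$ are at least $n$. We apply \eqref{shift} to the first $k-1$ positions and let $n\to\infty$. This gives
\[
\omega\big(R^\sigma_{c_j}(z_l)\big)=\omega\big(R^{\sigma_{i_k}}_{c_j}(z_l)\big),
\]
where the operator on the right acts in position $k$. That operator equals $z_l$ if $j\ne i_k$. If $j=i_k$, it equals
\[
a_jz_la_j^*+q_j^2b_jz_lb_j=z_l-(1-q_j^{2l+2})(z_l-z_{l-1}).
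\]
The invariance of $\omega$ now gives $\omega(z_l-z_{l-1})=0$.

\smallskip
\emph{Step 3. If $y\in\M$ is self-adjoint and $z$ is a weak$^*$ cluster point of $x_m\act y$, then $z\in M_i$.}

Since $x_0\act z=z$, the operator $X=(1\otimes(1-p))\Psi_\sigma(z)(1\otimes p)$ is fixed by all $R^{\sigma\otimes\pi}_{x_m}$. By Step 2 and the Cauchy--Schwarz inequality, $R^{\sigma\otimes\pi}_{x_m}(X-Q_nXQ_n)\to0$ weakly. Therefore $\|X\|\le\|Q_nXQ_n\|$ for all $n$.

By \eqref{fixed}, $\vartheta(x_m\act y')p=\pi(x_m)\vartheta(y')p$ for all $y'\in\M$. By the mean ergodic theorem, $\pi(x_m)\to p$ strongly. So $(1-p)\vartheta(x_m\act y')p\to0$ strongly, and \eqref{key} gives $\|Q_nXQ_n\|\le\epsilon_n$. Hence $X=0$. As $z$ is self-adjoint, $z\in M_i$.

\smallskip
\emph{Step 4. We have $i\in\Sigma(M_i)$.}

Choose a self-adjoint $y\in\M$ with $\sigma_i(E(y))\notin\C1$. Take $z$ as in Step 3, and put $Y=(\id\otimes\omega_\Omega)\Psi_\sigma(z)$. Since $\psi(x_m\act\,\cdot)=\psi$, slicing \eqref{key} by $\omega_\Omega$ gives
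\begin{equation}\label{close}
\|Q_n(Y-\sigma(E(y)))Q_n\|\le\epsilon_n .
\end{equation}
Suppose that $i\notin\Sigma(M_i)$. By \eqref{rightinv} and the choice $i_N=i$, the normal map $(\id\otimes\omega_\Omega)\Psi_\sigma$ sends the regular elements of $M_i$ into $\mathcal B(\ell_2(\mathbb Z_+)^{\otimes(N-1)})\otimes1$. So $Y$ lies in this algebra too.

Let $\zeta_n$ be the $(N-1)$-th tensor power of $n^{-1/2}(e_n+\dots+e_{2n-1})$. In each position, the corresponding vector states converge to $\varepsilon$ on $\Pol$. So $(\omega_{\zeta_n}\otimes\id)\sigma(E(y))\to\sigma_i(E(y))$ in norm. By \eqref{close}, these operators lie within $\epsilon_n$ of the scalars $(\omega_{\zeta_n}\otimes\id)(Y)$. This contradicts the choice of $y$.
\end{proof}

The part of type $1$ of a representation $\pi$ is a representation of $C(T)$. We write $\tau^\lambda$ for the unitary that represents the character $t\mapsto t^\lambda$. The next proposition is where adjacency in the Dynkin diagram enters.

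\begin{proposition}\label{adjacent}
Let $(M,E)$ be a boundary pair with fibre representation $\pi$, and let $j\notin\Sigma(M)$.
\begin{itemize}
\item[(i)] If $i$ is adjacent to $j$, then $\pi$ has no part of type $s_i$.
\item[(ii)] If $\pi$ has no part of type $s_j$, then $\tau^{\alpha_j}=1$ on the part of type $1$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $(\sigma_j\otimes\psi)\delta(y)=\psi(y)1$, the formula
\[
U(\zeta\otimes\vartheta(y)\Omega)=\sigma_j(y_{(-1)})\zeta\otimes\vartheta(y_{(0)})\Omega
\]
defines an isometry on $\ell_2(\mathbb Z_+)\otimes H$. It is onto because $\delta(\M)(\Pol\otimes1)$ spans $\Pol\otimes\M$. By \eqref{YD},
\begin{equation}\label{U}
U\big(\sigma_j(x_{(2)})\otimes\pi(x_{(1)})\big)=\big(\sigma_j(x_{(1)})\otimes\pi(x_{(2)})\big)U\qquad(x\in\Pol).
\end{equation}
Thus $\pi\otimes\sigma_j\cong\sigma_j\otimes\pi$.

(i) By (F3), every type $w$ occurring in $\pi\otimes\sigma_j$ is longer than $ws_j$. A part of type $s_i$ in $\pi$ would give a part of type $s_js_i$ in $\sigma_j\otimes\pi$. This is impossible, because the word $s_js_is_j$ is reduced.

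(ii) Let $H_1\subseteq H$ be the part of type $1$. By (F3) and the hypothesis, the part of type $s_j$ of both representations in \eqref{U} is $\ell_2(\mathbb Z_+)\otimes H_1$. So $U$ restricts to a unitary on this space. There, \eqref{U} with $x=u^j_{21}$ reads
\[
U(b_j\otimes\tau^{\varpi_j-\alpha_j})=(b_j\otimes\tau^{\varpi_j})U .
\]
Taking absolute values, we see that $U$ commutes with $b_j\otimes1$. So $U$ is the direct sum of the unitaries $U_n=(\omega_{e_n}\otimes\id)(U)|_{H_1}$, and
\[
U_n\tau^{\varpi_j-\alpha_j}=\tau^{\varpi_j}U_n .
\]
The states $\omega_{e_n}\sigma_j$ converge on $\Pol$ to the Haar measure of the circle $T_j=T\cap SU_{q_j}(2)$. Hence $(\omega_{e_n}\otimes\id)(U)$ converges strongly to the projection $\int_{T_j}V_t\,dt$. Since the $U_n$ are isometric, this projection is the identity on $H_1$. So $U_n\to1$ strongly, and $\tau^{\alpha_j}=1$.
\end{proof}

We next show that a small fibre representation produces a flag manifold. The Casimir operators used below are obtained by the standard quantum trace construction of central elements \cite{Dr}.

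\begin{proposition}\label{finite}
Let $(M,E)$ be a boundary pair whose fibre representation factors through $C(F)$ for a finite subgroup $F\subseteq T$. Then $E(M)=E(D(M))$.
\end{proposition}

\begin{proof}
We have $\pi(u_{kl})=\delta_{kl}\tau^{\lambda_l}$, so
\begin{equation}\label{diag}
\vartheta(u_{kl}\act y)=\delta_{kl}\,\tau^{\lambda_l}\vartheta(y)\tau^{-\lambda_l}.
\end{equation}
Thus $\N=\vartheta(\M)$ is invariant under conjugation by the commuting unitaries $V_s$ $(s\in T)$ and $\tau^\lambda$. It is the algebraic direct sum of the joint eigenspaces
\[
\N_{\chi,t}=\{b\in\N:\ V_sbV_s^*=s^\chi b,\ \ \tau^\lambda b\,\tau^{-\lambda}=t^\lambda b\ \text{ for all }s,\lambda\},
\]
where $\chi$ is a weight and $t\in F$. We first show that $\Psi(\M)\subseteq\Pol\otimes\N$ is stable under the projection onto $\Pol\otimes\N_{0,1}$.

Fix $u$, and let $X$ be the left $\Pol$-comodule with basis $(\xi_k)$ and coaction $\xi_k\mapsto\sum_lu_{kl}\otimes\xi_l$. By \eqref{YD},
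\[
X\otimes\M\to\M\otimes X,\qquad\xi_k\otimes y\mapsto\sum_l(u_{kl}\act y)\otimes\xi_l,
\]
is a comodule map. The braiding defined by the universal $R$-matrix and the inverse braiding give two comodule maps
\[
\M\otimes X\to X\otimes\M,\qquad y\otimes\xi_l\mapsto\sum_k\xi_k\otimes\ell^\pm_{kl}(y).
\]
Only the Cartan part of the $R$-matrix contributes to the diagonal entries. So $\ell^\pm_{ll}(y)=q^{\pm(\chi,\lambda_l)}y$ whenever $s\cdot y=s^\chi y$ for all $s\in T$. Composing these maps and taking the partial quantum trace over $X$, we obtain comodule endomorphisms of $\M$,
\[
C_u^\pm(y)=\sum_{k,l}r_l\,u_{kl}\act\ell^\pm_{kl}(y).
\]
By \eqref{diag}, $\vartheta C^\pm_u=m_u^\pm\vartheta$, where $m^\pm_u$ acts on $\N_{\chi,t}$ as the scalar
\begin{equation}\label{eigen}
\sum_lq^{(-2\rho\pm\chi,\lambda_l)}\,t^{\lambda_l}.
\end{equation}
Since $C_u^\pm$ is a comodule map, $\Psi C^\pm_u=(\id\otimes m^\pm_u)\Psi$.

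The scalar \eqref{eigen} is the classical character of highest weight $\lambda_1$, evaluated at the point $q^{-2\rho\pm\chi}t$ of the complexified torus. Suppose that, for all $u$ and both signs, it has the same value as for $(\chi,t)=(0,1)$. Then both points $q^{-2\rho\pm\chi}t$ are $W$-conjugate to $q^{-2\rho}$. So $t=1$ and $|2\rho\pm\chi|=|2\rho|$, which forces $\chi=0$. Each $\Psi(y)$ has only finitely many components, and we can therefore isolate its $(0,1)$-component by a polynomial in the operators $\id\otimes m^\pm_u$. So for every $y\in\M$ this component equals $\Psi(y_0)$ for some $y_0\in\M$. As $\omega_\Omega$ vanishes on the other eigenspaces, $E(y_0)=E(y)$.

On $\Psi(\M)$, right translation by $s\in T$ in the first leg agrees with conjugation by $V_s$ in the second. Hence $\Psi(y_0)\in(\Pol\cap B)\otimes\N_{0,1}$. Write $\Psi(y_0)=\sum_{k=0}^nf_k\otimes g_k$, where $f_k\in\Pol\cap B$, and $g_0=1,g_1,\dots,g_n\in\N_{0,1}$ are linearly independent. The $g_k$ commute with $\pi(\Pol)$, so \eqref{Psi} gives
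\[
\Psi\big(E_\K(x\act y_0)\big)=1\otimes\sum_kh(x\act f_k)\,g_k\qquad(x\in\Pol).
\]
By \eqref{Psi} again, $E_\K(x\act y_0)$ is fixed by $\G$, so it is a scalar. Thus $h(x\act f_k)=0$ for all $x$ and all $k\ge1$, and (F1) gives $f_k=0$ for $k\ge1$. Therefore $\Psi(y_0)=f_0\otimes1$, and $y_0\in D(M)$.

We have shown that $E(\M)\subseteq E(D(M))$. The right-hand side is weak$^*$ closed, being the image of a normal $*$-homomorphism, and the result follows.
\end{proof}

We can now prove the structure theorem. For $J\subseteq I$, let $J^\circ$ be the set of vertices of $J$ that have a neighbour in $J$. Thus $\Le_{J^\circ}$ is obtained from $\Le_J$ by discarding the simple factors of rank one.

\begin{theorem}\label{main}
Let $(M,\nu)$ be an ergodic stationary action of $\G$, and let $E:M\to B$ be as in Proposition \ref{bmap}. There are a subset $J\subseteq I$ and an equivariant normal unital embedding $\theta:L_\infty(\K/\Le_J)\to M$ with $E\theta=\id$ such that the following hold.
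\begin{itemize}
\item[(i)] Every equivariant normal unital $*$-homomorphism from a quantum flag manifold into $M$ is a restriction of $\theta$.
\item[(ii)] $E(M)\subseteq L_\infty(\K/\Le_{J^\circ})$.
\end{itemize}
In particular, if $J=J^\circ$, then $\theta E$ is an equivariant $\nu$-preserving conditional expectation of $M$ onto $\theta(L_\infty(\K/\Le_J))$.
\end{theorem}

\begin{proof}
The restriction of $E$ to $D(M)$ is an injective equivariant normal $*$-homomorphism. By (F2) its range is $B_J$ for some $J$. Let $\theta$ be its inverse. If $\theta':B_{J'}\to M$ is as in (i), then $E\theta'=\id$ by \eqref{rigid}. So the range of $\theta'$ lies in $D(M)$, and (i) follows.

By \eqref{SigmaJ}, assertion (ii) means that $\Sigma(M)\cap J^\circ=\emptyset$. So let $i\in\Sigma(M)$ and let $j$ be adjacent to $i$. We must show that $i\notin J$ or $j\notin J$. If $N\subseteq M$ is an invariant subalgebra to which Proposition \ref{finite} applies, then $E(N)=E(D(N))\subseteq B_J$, and hence
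\begin{equation}\label{miss}
\Sigma(N)\cap J=\emptyset .
\end{equation}
Let $M_i$ be given by Proposition \ref{contract}. We distinguish two cases.

Suppose that $j\in\Sigma(M_i)$. Apply Proposition \ref{contract} again, and put $N=(M_i)_j$. Then $j\in\Sigma(N)$. The fibre representation of $N$ has type $1$ and maps every $c_k$ to $1$, so it is a multiple of the counit. By \eqref{miss}, $j\notin J$.

Suppose that $j\notin\Sigma(M_i)$. The fibre representation of $M_i$ has only parts of types $1$ and $s_i$. By Proposition \ref{adjacent} it has type $1$, and it is supported on the subgroup
\begin{equation}\label{F}
F=\{t\in T:\ t^{\alpha_j}=1\text{ and }t^{\varpi_k}=1\text{ for all }k\ne i\}.
\end{equation}
Since $(\alpha_j,\alpha_i)\ne0$, the weights $\alpha_j$ and $\varpi_k$ $(k\ne i)$ are linearly independent. So $F$ is finite. By \eqref{miss} with $N=M_i$, we get $i\notin J$.

This proves (ii). The last assertion follows from (ii) and the equality $\nu=\nu_BE$.
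\end{proof}

\begin{corollary}\label{dichotomy}
Suppose that $K$ has no simple factor of rank one, and let $(M,\nu)$ be an ergodic stationary action of $\G$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $\nu$ is $\G$-invariant;
\item[(ii)] for some proper subset $J\subsetneq I$ there is an equivariant normal unital embedding $\theta:L_\infty(\K/\Le_J)\to M$ with $\nu\theta=\nu_B|_{B_J}$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $J$ be as in Theorem \ref{main}. If $J\ne I$, then (ii) holds. If $J=I$, then $J^\circ=I$, so $E=\nu(\cdot)1$ and $\nu$ is invariant. By \eqref{rigid}, $B_J$ has no normal invariant state when $J\ne I$, so the two cases exclude each other.
\end{proof}

For Lie groups the restriction concerning factors of rank one is necessary \cite{NZ1}. We make no claim about such factors here.

We finish with the intermediate factor theorem. Let $A$ be a $\G$-algebra. Following \cite{NV}, we make $L_\infty(\K)\vtp A$ a $\G$-algebra by means of $\Delta\otimes\id$ and
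\[
x\act(f\otimes a)=x_{(1)}fS(x_{(3)})\otimes x_{(2)}\act a .
\]
Let $\Ind(A)$ be the invariant subalgebra on which right translation by $t\in T$ in the first leg agrees with the action of $t$ on $A$. It contains $\delta(A)\cong A$ and $B\otimes1$ as invariant subalgebras. It is the quantum version of the diagonal action on $G/P\times X$, for a $G$-space $X$.

\begin{theorem}\label{ift}
Suppose that $K$ has no simple factor of rank one. Let $A$ be an ergodic $\G$-algebra with a faithful normal invariant state $\phi$. Then every invariant von Neumann algebra $M$ with $\delta(A)\subseteq M\subseteq\Ind(A)$ is generated by $\delta(A)$ and $L_\infty(\K/\Le_J)\otimes1$, for some $J\subseteq I$.
\end{theorem}

\begin{proof}
The map $E=\id\otimes\phi:\Ind(A)\to B$ is faithful, normal and equivariant. Let $\mathcal A$ be the algebra of regular elements of $A$.

We first check that $\Ind(A)$ is ergodic. A fixed element has the form $1\otimes b$, and then $\Phi(a)=E(\delta(a)(1\otimes b))$ is a normal equivariant map $A\to B$. By Proposition \ref{bmap}, $\nu_B\Phi=\phi(b)\phi$. Since the Poisson transform is injective, $\Phi(a)=\phi(a)\phi(b)1$. Applying $\varepsilon$ gives $\phi(ab)=\phi(a)\phi(b)$ for $a\in\mathcal A$, so $b$ is a scalar.

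Thus $(M,E)$ is a boundary pair. As $E$ is injective on $D(\Ind(A))\supseteq B\otimes1$, we have $D(M)=B_J\otimes1$ for some $J$. The regular elements of $M$ lie in $\Pol\otimes_{\rm alg}A$. The map $e=\varepsilon\otimes\id:\M\to A$ is an $\Pol$-linear $*$-homomorphism with $\psi=\phi e$. So the fibre representation of $M$ is contained in that of the boundary pair $(A,\phi(\cdot)1)$. For the latter pair $\Sigma(A)=\emptyset$. Every vertex has a neighbour, so by Proposition \ref{adjacent} its fibre representation has no part of any type $s_k$, and $\tau^{\alpha_k}=1$ for all $k$.

Consequently, for $i\in\Sigma(M)$, the fibre representation of $M_i$ factors through a finite group of the form \eqref{F}. Proposition \ref{finite} gives $i\notin J$. By \eqref{SigmaJ}, $E(M)\subseteq B_J$.

It remains to recover $M$. Let $\res:\Pol\to\Pol(\Le_J)$ be the restriction map, and let $\delta_J$ be the action of $\Le_J$ on $A$ obtained by restricting $\delta$. For $Y\in\M$ and $a\in\mathcal A$ we have $E(\delta(a)Y)\in\Pol\cap B_J$. On this algebra $\res=\varepsilon(\cdot)1$. Hence
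\[
(\id\otimes\phi)\big(\delta_J(a)(\res\otimes\id)(Y)\big)=\phi(a\,e(Y))1=(\id\otimes\phi)\big(\delta_J(a)\,\delta_J(e(Y))\big).
\]
Since $(\Pol(\Le_J)\otimes1)\delta_J(\mathcal A)$ spans $\Pol(\Le_J)\otimes\mathcal A$, we get $(\res\otimes\id)(Y)=\delta_J(e(Y))$. In other words, $e$ is $\Le_J$-equivariant.

Let $X\subseteq\M$ be a finite dimensional subcomodule containing $Y$. Approximate $e|_X$ weak$^*$ by linear maps $X\to\mathcal A$, and average these over $\Le_J$. This gives $\Le_J$-equivariant maps $g:X\to\mathcal A$ converging to $e|_X$. The elements $(\id\otimes g)(\Delta\otimes\id)(Y)$ then converge to $Y$, and they lie in the cotensor product of $\Pol$ and $\mathcal A$ over $\Pol(\Le_J)$. The bijection $f\otimes a\mapsto(f\otimes1)\delta(a)$ of $\Pol\otimes\mathcal A$ maps $(\Pol\cap B_J)\otimes\mathcal A$ onto this cotensor product. So $Y$ belongs to the von Neumann algebra generated by $\delta(A)$ and $B_J\otimes1$. Both of these algebras are contained in $M$, and the proof is complete.
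\end{proof}

\end{document}
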